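\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\newcommand{\IF}{\mathbb{F}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{Tr}

\theoremstyle{plain}
\newtheorem*{plainthm}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

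\begin{document}

\title{Painlev\'e Equations and Eisenstein's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a solution of the sixth Painlev\'e equation is algebraic as soon
as its Taylor coefficients at one regular point lie in a finitely generated
ring, provided its four exponents are not all rational. The initial conditions
are arbitrary. This gives the converse of Eisenstein's theorem, conjectured by
Lam and Litt, for all parameters outside a countable set. We prove the same for
rank two Schlesinger equations with any number of poles, when one pole moves
and its exponent is irrational.

\medskip\noindent
R{\tiny \'ESUM\'E}.\quad
Nous d\'emontrons qu'une solution de la sixi\`eme \'equation de Painlev\'e dont
les coefficients de Taylor en un point r\'egulier appartiennent \`a un anneau
de type fini est alg\'ebrique, pourvu que les quatre exposants ne soient pas
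tous rationnels.
\end{abstract}

\maketitle

\section{Introduction}

How can one tell whether a given solution of a nonlinear differential equation
is algebraic? For isomonodromy equations there is a topological answer: a
certain representation of a fundamental group should have a finite orbit under
a braid group. The subject of this article is an arithmetic answer, in which
one looks only at the denominators of the Taylor series.

The basic example is the sixth Painlev\'e equation (PVI):
$$\eta''=\Big(\frac1\eta+\frac1{\eta-1}+\frac1{\eta-t}\Big)\frac{(\eta')^2}2
-\Big(\frac1t+\frac1{t-1}+\frac1{\eta-t}\Big)\eta'$$
$$\qquad+\frac{\eta(\eta-1)(\eta-t)}{2t^2(t-1)^2}
\Big((\theta_4-1)^2-\frac{\theta_1^2\,t}{\eta^2}
+\frac{\theta_2^2(t-1)}{(\eta-1)^2}
+\frac{(1-\theta_3^2)t(t-1)}{(\eta-t)^2}\Big).$$
It describes the isomonodromic deformations of rank two Fuchsian systems with
poles at $0,1,t,\infty$, and the exponents $\theta_i\in\IC$ are the differences
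of the eigenvalues of the residues \cite{JM}. Finite braid group orbits were
obtained from real reflection groups by Dubrovin--Mazzocco \cite{DM} and from
complex reflection groups by Boalch \cite{Boa}, and were classified by
Lisovyy--Tykhyy \cite{LT} (see \cite{LLL,BM} for more poles). The monodromy is
however a transcendental function of the initial conditions, and so these
results do not say how to recognise an algebraic solution from its expansion
at a point.

Let us call a Laurent series \emph{integral} if its coefficients lie in a
finitely generated subring of $\IC$. For a series with rational coefficients
this means that only finitely many primes occur in the denominators.
Eisenstein's theorem says that algebraic series are integral. Lam and Litt
\cite{LL1} have conjectured the converse for solutions of any algebraic
differential equation, expanded at a non-singular point. (For linear equations
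this is attributed to Andr\'e and Christol, and is a relative of the
Grothendieck--Katz conjecture.) Their main theorem proves it for isomonodromy
equations, including PVI, when the linear system at the initial point is a
Picard--Fuchs equation. Such initial conditions are very special, and their
exponents are rational.

For arbitrary initial conditions the available tools are the algebraicity
criteria of the Chudnovskys, Andr\'e and Bost \cite{CC,And,Bost}. These
require the solution to be uniformised by a sufficiently large disc. They
apply to the first five Painlev\'e equations, whose solutions are meromorphic
functions of $t$ or of $\log t$ on the whole plane. They do not apply in
general to PVI, since the universal cover of the three-punctured sphere is a
disc of finite radius.

We will find the missing radius at the finite primes. Suppose that one of the
exponents does not reduce modulo $p$ to an element of $\IF_p$. It turns out
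that PVI then has only boundedly many solutions in characteristic $p$, all of
them algebraic, and that each has exactly one lift to the $p$-adic numbers.
This lift continues analytically to the complement of a few discs of radius
about $p^{-1/Cp}$, with $C$ independent of $p$. An integral solution has to
coincide with such a lift, and so it gains a factor $p^{1/Cp}$ in its radius at
each of these primes. The product of these factors is infinite. This leads to
the main result:

\begin{plainthm}
Suppose that $\theta_1,\theta_2,\theta_3,\theta_4$ are not all rational, and
let $\eta$ be any solution of PVI which is meromorphic near a point
$t_0\ne0,1$. Then $\eta$ is algebraic if and only if its Laurent series at
$t_0$ is integral.
\end{plainthm}

The proof works for any number of poles (Theorem \ref{thm: schles}) and rests
on a criterion valid for general ordinary differential equations
(Theorem \ref{thm: criterion}). We do not settle the case of rational
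exponents. There we show only that an integral solution must start from a
linear system with nilpotent $p$-curvatures (Remark \ref{rmk: rational}).

Several of the ingredients have well-known models. The use of large $p$-adic
domains goes back to the Borel--Dwork theorem, and was developed for curves by
Bost and Chambert-Loir \cite{BCL}. The continuation we need is a nonlinear
version of the factorisation theorem of Dwork--Robba \cite{DR}. The index
argument in Lemma \ref{lem: unique} is the one used by Katz for rigid local
systems \cite{Katz}. The first integral behind Section 3 is the Hitchin map in
characteristic $p$ \cite{LP}; explicit integrals of the Painlev\'e equations in
characteristic $p$ appear in \cite{JLR}, and the $p$-curvature of isomonodromy
foliations is studied in \cite{LL1,LL2}.

Section 2 recalls the moduli spaces on which the equations live. In Section 3
we determine their solutions in characteristic $p$, and in Section 4 we prove
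the algebraicity criterion. Section 5 puts these together and Section 6 gives
examples.

\section{The rank two systems}

Fix $n\ge4$ and put $r=2(n-3)$. We consider connections on the $x$-sphere with
poles at distinct fixed points $a_1,\dots,a_{n-1}\in\IC$ and at one moving
point $a_n=t$, and write $D=a_1+\dots+a_n$. Choose exponents such that
\begin{equation}\label{eqn: generic}
\theta_i\ne0\ \text{ for all $i$},\qquad
\pm\theta_1\pm\dots\pm\theta_n\ne0\ \text{ for all choices of signs}.
\end{equation}
(This can be arranged by adding even integers to the $\theta_i$.)

Let $E$ be a rank two bundle of degree zero on $\IP^1$, with a connection
$\nabla:E\to E\otimes\Omega^1(D)$. The pair is \emph{semistable} if it has no
invariant line subbundle of positive degree. We call it a \emph{system} if it
is semistable and its residue $A_i$ at $a_i$ has eigenvalues $\pm\theta_i/2$
for each $i$. Fuchsian systems on the trivial bundle, with these eigenvalues,
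are examples. By \eqref{eqn: generic} and the residue theorem a system has no
invariant subbundle of degree zero either. Hence its horizontal endomorphisms
are scalar, and any nonzero horizontal map between systems is an isomorphism.

Given two systems with the same poles, let $\cK(E_1,E_2)$ be the complex
$$\sHom(E_1,E_2)\overset{\nabla}{\longrightarrow}\cK^1
\subset\sHom(E_1,E_2)\otimes\Omega^1(D),$$
where $\cK^1$ consists of the forms whose residues are off-diagonal with
respect to the eigenlines of the $A_i$. Then $\IH^0$ is the space of horizontal
maps $E_1\to E_2$, and by Serre duality $\IH^2$ is dual to the space of
horizontal maps $E_2\to E_1$. Riemann--Roch gives
\begin{equation}\label{eqn: euler}
\dim\IH^0-\dim\IH^1+\dim\IH^2=4-(2n-4)=2-r.
\end{equation}

Let $\Lambda\subset\IC$ be a finitely generated ring containing $1/2$, the
fixed $a_i$ and the $\theta_i$, in which the differences $a_i-a_j$ and the
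numbers in \eqref{eqn: generic} are units. We will enlarge $\Lambda$ whenever
convenient. Put $U=\Spec\Lambda[t,1/\prod_{i<n}(t-a_i)]$. The following facts
are standard.

\smallskip\noindent
1) Semistable pairs have a coarse moduli space, quasi-projective over
$\IP^1_\Lambda$ \cite[Theorem 1.1]{Lan}. Here $t$ runs over the whole sphere,
so that $D$ need not be reduced. The systems form a closed subscheme $\M$ of
the part lying over $U$. Let $\Mbar$ be its closure.

\smallskip\noindent
2) (Langton's theorem, in the form of \cite[\S5]{Lan}.) A pair over a discrete
valuation ring whose generic fibre is semistable can be modified along the
special fibre so that this too becomes semistable.

\smallskip\noindent
3) $\M\to U$ is smooth of relative dimension $r$, and its vertical tangent
space at $E$ is the space $\IH^1(\cK(E,E))$ of first order deformations
\cite{IIS}.

\smallskip\noindent
4) Isomonodromy defines a vector field $\xi$ on $\M$ with $\xi t=1$
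\cite{IIS,LL1}. One translates a neighbourhood of $x=t$ by $\epsilon$, where
$\epsilon^2=0$, and reglues using $\nabla$; this makes sense in any
characteristic. If $F$ is a ring with a derivation $\partial$ such that
$\partial t=1$, we call $z\in\M(F)$ a \emph{solution} if $\partial z=\xi(z)$.
For a separably closed field $F$, or its ring of dual numbers, this means that
$\partial$ lifts to an operator $\nabla_t$ on $E$, commuting with
$\nabla_x=\nabla_{d/dx}$, such that
\begin{equation}\label{eqn: lax}
\nabla_t\text{ is regular for }x\ne t,\qquad
\nabla_t+\nabla_x\text{ is regular at }x=t.
\end{equation}
On the trivial bundle these are Schlesinger's equations.

\smallskip\noindent
5) (The Painlev\'e property \cite{Mal,IIS}.) Holomorphic solutions continue in
$\M(\IC)$ along every path in $U(\IC)$.

\smallskip
We call a local holomorphic solution integral, or algebraic, if its coordinates
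in an affine chart of $\M$ are so. At a Fuchsian system with irreducible
monodromy one may use $\tr(A_iA_j)$ and $\tr(A_iA_jA_l)$ as coordinates. We
will prove:

\begin{thm}\label{thm: schles}
If the exponent $\theta_n$ of the moving pole is irrational, then every
integral solution $z$ of $\partial z=\xi(z)$ at a point $t_0\in U(\IC)$ is
algebraic.
\end{thm}

One more piece of notation is needed. Let $z$ be a solution over a field and
let $N$ be the vertical tangent space at $z$. Linearising the equation gives
the \emph{variational connection} $\cD$ on $N$, such that $z+\epsilon\delta$ is
a solution if and only if $\cD\delta=0$. In characteristic $p$, if
$\partial^p=0$, its $p$-curvature $\Psi=\cD^p$ is a linear endomorphism of $N$.

\section{Solutions in characteristic $p$}

In this section $k$ is an algebraically closed field of characteristic $p>n$,
and we fix a homomorphism $\Lambda\to k$. Put $m_i=(\theta_i^p-\theta_i)/2\in
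k$ and assume that $m_n\ne0$, that is $\theta_n\notin\IF_p$.

\begin{prop}\label{prop: modp}
There is a number $d$, depending only on $n$, such that every solution
$z\in\M(k((t-t_0)))$ has the following properties.
\begin{enumerate}
\item[(a)] The coordinates of $z$ generate an extension $L$ of $k(t)$ whose
degree and genus are at most $d$.
\item[(b)] If $\Gamma$ is the smooth complete curve with function field $L$,
then $z$ extends to a morphism $\Gamma\to\Mbar$.
\item[(c)] The $p$-curvature $\Psi$ of the variational connection is
invertible.
\end{enumerate}
\end{prop}

Let $F$ be a separable closure of either $k(t)$ or $k((t-t_0))$. The constants
of $\partial=d/dt$ form the separably closed field $F^p$. Write
$$X=x^p,\quad X_i=a_i^p,\quad T=X_n=t^p,\quad
\Pi=\prod_{i=1}^n(X-X_i)=(X-T)\Pi_0.$$
A prime will denote $d/dX$, and a dot the derivation $d/dT$ of $F^p$, applied
to coefficients.

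Consider a solution over $F$. Adding a scalar to $\nabla_t$, we may assume that
both operators act trivially on $\det E$. Then
$$\psi_x=\nabla_x^p,\qquad\psi_t=\nabla_t^p$$
are trace-free rational endomorphisms of $E$ which commute with $\nabla_x$ and
$\nabla_t$. Since
\begin{equation}\label{eqn: jacobson}
\vartheta^p-\vartheta=(X-X_i)\psi_x\qquad\text{for }\vartheta=(x-a_i)\nabla_x,
\end{equation}
the endomorphism $(X-X_i)\psi_x$ is regular at $a_i$, with value $A_i^p-A_i$.
At infinity $\psi_x=O(X^{-2})$. By \eqref{eqn: lax}, $\psi_t$ is regular for
$x\ne t$ and $\psi_t+\psi_x$ is regular at $x=t$. Therefore
$$M:=(X-T)\psi_t$$
is regular on the affine line and is $O(X)$ at infinity, and
$M(t)=-(A_n^p-A_n)\ne0$. The function $R:=-\det M$ is killed by $d/dx$ and by
$\partial$, so it is a polynomial in $F^p[X]$ of degree at most two.

\begin{lem}\label{lem: data}
We have $\psi_x=SM/\Pi$ for a polynomial $S\in F^p[X]$ of degree at most $n-3$.
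Moreover there are $\rho_1,\dots,\rho_n\in F^p$ such that $M(a_i)$ acts by
$\pm\rho_i$ on the $\pm\theta_i/2$ eigenline of $A_i$, and
\begin{equation}\label{eqn: data}
R(X_i)=\rho_i^2,\qquad S(X_i)\rho_i=\Pi'(X_i)\,m_i,\qquad\rho_n=-m_n.
\end{equation}
\end{lem}

\begin{proof}
Commuting trace-free $2\times2$ matrices are proportional, so $\Pi\psi_x=SM$
for a rational function $S$. It lies in $F^p(X)$, because $\psi_x$ and $M$ are
horizontal. If $S$ had a pole at $X=Y$ then $M/(X-Y)$ would be regular
everywhere, and if $\deg S>n-3$ then $M$ would be. Either way we would get a
horizontal endomorphism which is not scalar. Next $M(a_i)$ commutes with $A_i$,
since $M$ is horizontal, and this defines $\rho_i$. The equations follow from
the values of $(X-X_i)\psi_x$ and $M$ found above. Finally $\rho_i^2\in F^p$
implies $\rho_i\in F^p$.
\end{proof}

We call $(R,S,\rho)$ the \emph{spectral data} of the solution. Note that
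\begin{equation}\label{eqn: at T}
R(T)=m_n^2\ne0,\qquad S(T)=-\Pi_0(T)\ne0.
\end{equation}
We regard $R$ and $S$ as binary forms of degrees $2$ and $n-3$, so that they
may have zeros at infinity. All their finite zeros lie in $F^p$.

\begin{lem}\label{lem: coprime}
The forms $R$ and $S$ have no common zero, and $(R,S,\rho)$ is an isolated
reduced solution of the equations \eqref{eqn: data} over $k(T)$.
\end{lem}

\begin{proof}
Put $G=2R\dot S+S\dot R$ and $R_1=(X-T)R'-2R$. Then $\deg R_1\le1$ and
$R_1(T)\ne0$. We claim that
\begin{equation}\label{eqn: closed}
(X-T)G+2RS=\Pi_0R_1.
\end{equation}
(This says that the one-form $\sqrt R\,(S\,dX/\Pi+dT/(X-T))$ is closed.) The
difference $Z$ of the two sides has degree at most $n$. For $i<n$ we have
$S(X_i)\rho_i=\Pi_0'(X_i)(X_i-T)m_i$, whence
$$(X_i-T)G(X_i)=2\rho_i(X_i-T)\frac{d}{dT}\big(S(X_i)\rho_i\big)
=-2\rho_i^2S(X_i),$$
and so $Z(X_i)=0$. By \eqref{eqn: at T} we also have $Z(T)=0$ and
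$$Z'(T)=\big[2R(\dot S+S'+\Pi_0')+S(\dot R+R')\big]_{X=T},$$
which vanishes, as one sees by differentiating \eqref{eqn: at T} with respect
to $T$. Thus $Z$ has $n+1$ zeros and \eqref{eqn: closed} holds.

If $R$ and $S$ both vanished at infinity, the left side of \eqref{eqn: closed}
would have degree at most $n-2$, whereas the right side has degree at least
$n-1$. Suppose they have a finite common zero $Y$, and let $j\in\{0,1\}$ be the
order of $\Pi_0$ at $Y$. If $j=1$ then $Y\in k$, so that $\dot R$ and $\dot S$
also vanish at $Y$. In both cases the left side of \eqref{eqn: closed} has
order at least $1+j$ at $Y$. Hence $R_1(Y)=0$, and as $Y\ne T$ this forces
$R=c(X-Y)^2$. But then $\dot R$ has order at least $1+j$ at $Y$, and the left
side has order at least $2+j$. The right side has order exactly $1+j$, a
contradiction.

Now let $(\delta R,\delta S,\delta\rho)$ solve the linearisation of
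\eqref{eqn: data}, with $T$ fixed. The polynomial $2R\,\delta S+S\,\delta R$
has degree at most $n-1$, and its value at $X_i$ is
$2\rho_i\,\delta(S(X_i)\rho_i)=0$ for all $i$. So it is zero. Since $R$ and $S$
are coprime, $\delta R$ is a constant multiple of $R$, and the constant is zero
because $\delta R(T)=0$. It follows that $\delta S=0$. Finally
$\rho_i\,\delta\rho_i=S(X_i)\,\delta\rho_i=0$, and $\rho_i$ and $S(X_i)$ are
not both zero.
\end{proof}

\begin{lem}\label{lem: unique}
Two solutions over $F$ with the same spectral data are equal. For every
solution $\Psi$ is invertible.
\end{lem}

\begin{proof}
Let $E_1,E_2$ be two such solutions. The differential of $\cK=\cK(E_1,E_2)$ is
linear over functions of $X$, so its cokernel $\mathcal H$ is a coherent sheaf
on the $X$-sphere. As we are on a curve, $\IH^1(\cK)\to H^0(\mathcal H)$ is
surjective. We will exhibit torsion in $\mathcal H$.

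Let $Y=y^p$ be a zero of $S$, of multiplicity $j$. (If $Y=\infty$, use the
coordinate $1/x$ in what follows.) Then $Y\ne T$ and $R(Y)\ne0$. Over the
formal neighbourhood of $y$ each system splits into the eigenlines $E^\pm$ of
$M$, with eigenvalues $\pm\sqrt R$, and these are preserved by $\nabla_x$ and
$\nabla_t$. If $y$ is a pole $a_i$ we take $\sqrt R=\rho_i$ there, so that in
both systems $E^\pm$ restricts to the $\pm\theta_i/2$ eigenline of $A_i$. Thus
the completion of $\cK$ at $y$ has two direct summands
$$\cL\overset{\nabla}{\longrightarrow}\cL\otimes\Omega^1(D),\qquad
\cL=\sHom(E_1^\pm,E_2^\mp),$$
and on these
\begin{equation}\label{eqn: on L}
\nabla_x^p=\mp2S\sqrt R/\Pi,\qquad\nabla_t^p=\mp2\sqrt R/(X-T).
\end{equation}

The cokernel $Q$ of each summand has dimension $j$. Indeed, if $y$ is not a
pole then $\nabla_x^p$ is injective on $\cL$ with cokernel of dimension $pj$,
so $\nabla_x$ has cokernel of dimension $j$. If $y=a_i$ then by
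\eqref{eqn: jacobson} the operator $\prod_{c\in\IF_p}(\vartheta-c)$ is
injective with cokernel of dimension $pj$. Its $p$ factors have the same index,
since multiplication by $x-a_i$ intertwines each with the next. So $\vartheta$
has cokernel of dimension $j$.

The spaces $Q$ are torsion summands of the completed stalks of $\mathcal H$, so
their elements come from global sections. Summing over the zeros of $S$ and the
two signs we obtain a surjection
\begin{equation}\label{eqn: surj}
\IH^1(\cK)\longrightarrow\bigoplus Q
\end{equation}
onto a space of dimension $2(n-3)=r$. By \eqref{eqn: euler}, $\IH^0$ or $\IH^2$
is nonzero. Hence $E_1\cong E_2$.

Now take $E_1=E_2$. Then $\IH^1(\cK)=N$ has dimension $r$, so
\eqref{eqn: surj} is an isomorphism. Suppose $\cD\delta=0$. Near $y$ the
solution $z+\epsilon\delta$ is given by commuting operators
$\nabla_x+\epsilon\phi_x$ and $\nabla_t+\epsilon\phi_t$ with $\phi_t$ regular,
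so that $\nabla_t\phi_x=\nabla_x\phi_t$. The image of $\delta$ in $Q$ is the
class of the $\cL$-component of $\phi_x\,dx$, and is therefore killed by
$\nabla_t$. But $\nabla_t^p$ is a unit at $y$, by \eqref{eqn: on L}. So this
image is zero for every $Q$, and $\delta=0$. Thus $\cD$ is injective, and hence
so is the linear map $\Psi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: modp}]
Part (c) is contained in Lemma \ref{lem: unique}. The vertical vector field
$\xi^p$ vanishes at $z$, because $\partial^p=0$, and its linearisation there is
$\Psi$ up to sign. So $z$ is an isolated reduced zero of $\xi^p$, and is
defined over the separable closure of $k(t)$, which we now take for $F$.

By Lemma \ref{lem: coprime} the spectral data generate a finite separable
extension $L'$ of $k(T)$. This is the function field of a curve which is an
irreducible component of the variety \eqref{eqn: data} in the space of all
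$(T,R,S,\rho)$. By B\'ezout's theorem the degree of this curve, and hence also
its genus, is bounded in terms of $n$. By Lemma \ref{lem: unique} any
automorphism of $F$ over $k(t)$ which fixes the spectral data fixes $z$. Thus
$L\subset L'(t)=(L')^{1/p}$, and (a) follows.

For (b), choose a finite extension of $L$ over which the system and its data
are defined, and a place of it, with valuation ring $V$. We must extend $z$
over $V$. After a constant M\"obius transformation keeping all the poles finite
we may assume that $t\in V$.

We first show that $S^2R=-\Pi^2\det\psi_x$ has coefficients in $V$. If not,
rescale $S$ and $R$ to polynomials $S_*,R_*$ of Gauss norm one. Then
\eqref{eqn: data} gives
$$|S_*(X_i)|^2\,|R_*(X_i)|<|\Pi'(X_i)|^2\le1\qquad(i=1,\dots,n).$$
The reduction of $S_*R_*$ is nonzero of degree at most $n-1$, and it vanishes
at the reductions of all the $X_i$. So two of these coincide, say
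$\varepsilon=|T-X_1|<1$, and the zero at this point is simple. Hence one of
$S_*,R_*$ takes unit values at $T$ and $X_1$. Since
$|\Pi'(T)|=|\Pi'(X_1)|=\varepsilon$, the other one, $f$, satisfies
$|f(T)|,|f(X_1)|<\varepsilon$. Then $|f(T)-f(X_1)|<|T-X_1|$, so the reduction
of $f$ has a double zero, a contradiction.

Let $v$ be a local generator of the dual of $\Omega^1(D)$ on $\IP^1_V$. Then
$v^p=fv$ for a regular function $f$, and by what we have just shown
$(\nabla_v^p-f\nabla_v)^2$ is multiplication by a regular function. So
$\nabla_v$ satisfies a monic equation, and any coherent extension of $E$ to
$\IP^1_V$ generates a coherent extension stable under $\nabla$. Its double dual
is a vector bundle. By Langton's theorem we may make the special fibre
semistable, and we obtain a point of $\Mbar(V)$.
\end{proof}

\section{An algebraicity criterion}

In this section $\Lambda$ and $U$ are as before (with any number of points
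$a_i$), but $\Mbar$ may be any quasi-projective scheme over $\IP^1_\Lambda$
whose restriction $\M$ to $U$ is smooth of relative dimension $r$. Likewise
$\xi$ may be any vector field on $\M$ with $\xi t=1$. By a \emph{reduction
modulo $p$} we mean base change to the algebraic closure $k$ of the residue
field of a minimal prime $\gp$ of $p\Lambda$.

\begin{thm}\label{thm: criterion}
Let $z\in\M(\Lambda[[t-t_0]])$ be a solution. Suppose there are a number $d$
and a set $\cP$ of primes with $\sum_{p\in\cP}(\log p)/p=\infty$, such that for
each $p\in\cP$ some reduction $\bar z$ of $z$ modulo $p$ has the properties
{\rm(a), (b), (c)} of Proposition \ref{prop: modp}. Then $z$ is algebraic.
\end{thm}

We may localise $\Lambda$ and discard finitely many primes. So assume that all
$p\in\cP$ exceed $d$, and that $\Lambda=\Lambda_0[1/g]$ is \'etale over
$\IZ[w]=\IZ[w_1,\dots,w_h]$, where $\Lambda_0$ is finite and free over $\IZ[w]$
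and $g\in\IZ[w]$. Embed $\Mbar$ in a projective space with coordinates
$x_0,x_1,\dots$, such that $x_0$ is invertible at $z(t_0)$. It is enough to
show that $u=(x_1/x_0)(z)\in\Lambda[[t-t_0]]$ is algebraic. Below, $C$ denotes
constants which do not depend on $p$ or on the auxiliary polynomials.

Fix $p\in\cP$, and lift $\Lambda\to k$ to a map into the Witt vectors $W=W(k)$.
This induces the valuation $v_\gp$. Let $\cO$ be the unramified extension, with
residue field $L$, of the $p$-adic completion of $W[t]_{(p)}$. The derivation
$d/dt$ extends to $\cO$.

For each point $b\in\Gamma$ put $\tau=t$, or $\tau=1/t$ if $t(b)=\infty$. Since
$p>d$ there is a local coordinate $s$ at $b$ with $\tau=\tau(b)+s^e$, where
$e=e_b$ is prime to $p$. Lift $\tau(b)$ to $\tau_b\in W$, taking the given lift
if $t(b)$ is one of the $a_i$ or $\infty$. Let $\cE_b$ be the $p$-adic
completion of $W[[s]][1/s]$. By Hensel's lemma the substitution
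$\tau=\tau_b+s^e$ extends to an embedding $\cO\to\cE_b$, compatible with
derivations, which lifts $L\to k((s))$. The inclusion $L\subset k((t-t_0))$
defines a point $b_0\in\Gamma$, and there we take $s=t-t_0$.

By (c) the operator $\cD$ is bijective on $N$, over $L$ and over each $k((s))$.
A solution modulo $p^j$ lifts to a point of $\M$ modulo $p^{j+1}$, and moving
this point by $p^j\delta$ changes $\partial z-\xi(z)$ by $p^j\cD\delta$. It
follows that $\bar z$ lifts to a unique solution $\tilde z\in\M(\cO)$, and that
its lift to each $\cE_b$ is unique as well. In particular \emph{the expansion
of $\tilde z$ at $b_0$ is the given solution $z$}. The next lemma controls the
expansions at the other points.

Over each of the two affine lines with coordinates $\tau=t,1/t$, cover $\Mbar$
by finitely many affine charts, each contained in one of the sets $x_l\ne0$.
In a chart, $\Mbar$ is given by polynomial equations $I(\tau,y)=0$ in variables
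$y=(y_1,\dots,y_q)$. Let $\pi(\tau)=0$ be the reduced equation of the
complement of $U$. There is an integer $a\ge1$, independent of $p$, with two
properties: $\pi^a\,dy/d\tau$ is given by polynomials in $\tau,y$; and $\pi^a$
lies in the ideal generated by $I$ and the minors of size $q-r$ of the Jacobian
matrix $J=\partial I/\partial y$. For each $b$ we use a chart containing the
image of $b$, which is possible by (b).

\begin{lem}\label{lem: overconv}
There are integers $\mu_b\ge0$ with $\sum_{b\in\Gamma}\mu_b\le Cp$, such that
the coordinates of $\tilde z$ in $\cE_b$ have the form
$$y=y^{(0)}+\sum_{j\ge1}p^j\,s^{-(2j-1)\mu_b}\,y^{(j)},\qquad
y^{(j)}\in W[[s]]^q.$$
\end{lem}

\begin{proof}
Put $\lambda=\lambda_b=0$ if $b$ lies over $U$, and $\lambda=ae_b$ otherwise.
Then $\sum\lambda_b\le C$. The coordinates of $\tilde z$ satisfy
$$\Phi(y):=\Big(I(y),\ s^\lambda\frac{dy}{ds}-B(y)\Big)=0,$$
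where $I$ and $B$ are polynomials with coefficients in $W[[s]]$, and their
reduction $\bar y$ lies in $k[[s]]^q$. The linearisation of $\Phi$ at $\bar y$
is
$$\Phi'\delta=(J\delta,\ s^\lambda\cD_s\delta),\qquad
\cD_s=\frac{d}{ds}-s^{-\lambda}\frac{\partial B}{\partial y}(\bar y).$$
The restriction of $\cD_s$ to $N=\ker J$ is the variational connection in the
coordinate $s$. Let $\Psi_s$ be its $p$-th power. Write $\mathbb L=k[[s]]^q$,
and observe that $\cD_s$ maps $s^{-i\lambda}\mathbb L$ into
$s^{-(i+1)\lambda}\mathbb L$ for all $i$. Hence $s^{p\lambda}\Psi_s$ preserves
the lattice $N\cap\mathbb L$, and
$$\nu_b:=\ord_s\det\Psi_s+rp\lambda_b\ge0.$$
This is a multiple of $p$, since $\det\Psi_s$ has derivative zero. Define
$\mu=\mu_b=p\lambda_b+\nu_b$. The $p$-curvature is $p$-linear in the vector
field, so the expressions $\det\Psi_s\,(ds)^{rp}$ are the expansions of a
single nonzero rational section of $(\Omega^1_\Gamma)^{\otimes rp}$. Therefore
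$$\sum_b\mu_b=(r+1)p\sum_b\lambda_b+rp\deg\Omega^1_\Gamma\le Cp,$$
by the bound on the genus.

Next we show, for $\delta\in k((s))^q$, that
\begin{equation}\label{eqn: estimate}
\text{if $\Phi'\delta$ has no pole, then }\delta\in s^{-\mu}\mathbb L.
\end{equation}
The matrix $J(\bar y)$ has rank $q-r$, and one of its minors of this size has
order at most $\lambda$. So we may write $\delta=\delta_1+\delta_2$ with
$\delta_1\in s^{-\lambda}\mathbb L$ and $\delta_2\in N$. Then
$\cD_s\delta_2\in s^{-2\lambda}\mathbb L$. Applying $\cD_s^{p-1}$ gives
$s^{p\lambda}\Psi_s\delta_2\in s^{-\lambda}\mathbb L$, and Cramer's rule gives
$\delta_2\in s^{-\lambda-\nu_b}\mathbb L$. This proves \eqref{eqn: estimate}.

Let $y^{(0)}$ be any lift of $\bar y$. Suppose that $y^{(j)}$ has been found for
$j<\kappa$, where $\kappa\ge1$, so that $y=\hat y+p^\kappa\delta$ with $\hat y$
the partial sum. Modulo $p$ we have $\Phi'\delta=-p^{-\kappa}\Phi(\hat y)$.
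Expand $\Phi(\hat y)$ about $y^{(0)}$. The constant term has no pole. The
linear terms have no pole if $\mu=0$, and otherwise they have poles of order at
most $(2\kappa-3)\mu+1\le(2\kappa-2)\mu$. Every term of higher degree lies in
$p^js^{-(2j-2)\mu}W[[s]]$ for some $j\ge2$. Thus modulo $p^{\kappa+1}$ the pole
of $\Phi(\hat y)$ has order at most $(2\kappa-2)\mu$. Now $\Phi'$ commutes with
multiplication by $s^\mu$, because $p$ divides $\mu$. So \eqref{eqn: estimate}
shows that modulo $p$ the pole of $\delta$ has order at most $(2\kappa-1)\mu$.
This gives $y^{(\kappa)}$.
\end{proof}

We can now prove a $p$-adic Schwarz lemma, simply by counting zeros and poles
on $\Gamma$.

\begin{lem}\label{lem: schwarz}
There is a number $C_p$ with the following property. Let $P\in\Lambda[t,Y]$
have degree at most $H$ in $t$ and at most $4d$ in $Y$, and suppose that
$P(t,u)=c\,(t-t_0)^\ell+\cdots$ with $c\ne0$. Then
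$$\ell\le Cp\,v_\gp(c)+dH+C_p.$$
\end{lem}

\begin{proof}
View $P(t,u)$ as an element of $\cO$ by means of $\tilde z$, and write it as
$p^\kappa f$, where $f$ has nonzero reduction $\bar f\in L$. The expansion at
$b_0$ shows that $\kappa\le v_\gp(c)$ and $\ord_{b_0}\bar f\ge\ell$.

Take any other point $b$, whose chart lies in $x_l\ne0$, say. Put $e'_b=e_b$ if
$t(b)=\infty$ and $e'_b=0$ otherwise. Then $s^{e'_bH}(x_0/x_l)^{4d}P(t,u)$ is a
polynomial in $y$ with coefficients in $W[[s]]$. By Lemma \ref{lem: overconv}
its pole modulo $p^{\kappa+1}$ has order at most $2\kappa\mu_b$. Hence
$$\ord_b\bar f\ge-2\kappa\mu_b-e'_bH-4d\ord_b(x_0/x_l)(\bar z).$$
Now sum over $\Gamma$. We have $\sum\ord_b\bar f=0$ and $\sum e'_b\le d$, and
the sum of the last terms is finite and independent of $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: criterion}]
Fix a basis of $\Lambda_0$ over $\IZ[w]$. For $f\in\Lambda_0$ let $\|f\|$ be
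the sum of the absolute values of the coefficients of its coordinates, a
monomial of degree $i$ in $w$ being weighted by $2^i$. Then
$\|ff'\|\le C\|f\|\,\|f'\|$, and a bound $\|f\|\le e^{Cj}$ implies that $f$ has
degree $O(j)$ in $w$. Say that $f\in\Lambda$ has \emph{size $O(j)$} if
$g^{Cj}f\in\Lambda_0$ and $\|g^{Cj}f\|\le e^{Cj}$.

The $j$-th Taylor coefficient $u_j$ of $u$ has size $O(j+1)$. Indeed
$j!\,u_j$ is the value of $\xi^j(x_1/x_0)$ at $z(t_0)$, and in an affine chart
$\xi$ is a polynomial vector field. By induction $g^{C(j+1)}j!\,u_j$ lies in
$\Lambda_0$ and has norm at most $j!\,e^{C(j+1)}$. Since $u_j\in\Lambda$,
Gauss's lemma shows that only primes dividing $g$ can occur in the denominators
of $g^{C(j+1)}u_j$. Each occurs in $j!$ with exponent at most $j$, so a further
factor $g^j$ clears them. The same bound on sizes then holds for the powers
$u^i$ with $i<4d$.

Suppose $u$ is transcendental. For large $H$ we look for a nonzero polynomial
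$$P=\sum_{i<H}\ \sum_{j<4d}c_{ij}(t-t_0)^iY^j,\qquad c_{ij}\in\Lambda_0,$$
such that $P(t,u)$ vanishes at $t_0$ to order at least $2dH$. These are $2dH$
linear equations in $4dH$ unknowns, with coefficients of size $O(H)$. Let the
$c_{ij}$ have degree at most $C_1H$ in each $w_l$. After clearing denominators
the equations have degree at most $(C_1+C)H$ in each $w_l$. So if $C_1$ is a
large enough constant we get a linear system over $\IZ$, with coefficients at
most $e^{CH}$, in which there are at least $3/2$ times as many unknowns as
equations. By Siegel's lemma there is a nonzero solution with all the $c_{ij}$
of size $O(H)$.

Write $P(t,u)=c\,(t-t_0)^\ell+\cdots$ with $c\ne0$. Then $\ell\ge2dH$ and $c$
has size $O(\ell)$. The norm of $g^{C\ell}c$ from $\Lambda_0$ to $\IZ[w]$ is a
nonzero polynomial with coefficients at most $e^{C\ell}$, and it is divisible
by $p^{v_\gp(c)}$ for each $p\in\cP$. So for every finite subset
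$\cP'\subset\cP$, Lemma \ref{lem: schwarz} gives
$$\sum_{p\in\cP'}\frac{\log p}{p}\Big(\frac\ell2-C_p\Big)\le C\ell.$$
Dividing by $\ell$ and letting $H$ tend to infinity we find
$\sum_{p\in\cP'}(\log p)/p\le2C$. The constant does not depend on $\cP'$, and
this contradicts the hypothesis.
\end{proof}

\section{Integral solutions}

\begin{proof}[Proof of Theorem \ref{thm: schles}]
Enlarge $\Lambda$ so that $z\in\M(\Lambda[[t-t_0]])$. Let $\cP$ be the set of
primes $p>n$ for which $\theta_n\notin\IF_p$ in some reduction modulo $p$. If
$\theta_n$ is transcendental then $\cP$ contains all large primes. Otherwise it
contains all large primes which do not split completely in $\IQ(\theta_n)$, and
these have positive density. In both cases $\sum_{p\in\cP}(\log p)/p=\infty$.
Proposition \ref{prop: modp} supplies the remaining hypotheses of Theorem
\ref{thm: criterion}.
\end{proof}

\begin{proof}[Proof of the main theorem]
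One direction is Eisenstein's theorem. For the other, note that the integral
Laurent series at $t_0$ form a field $\cI$ which contains $\IC(t)$ and is
closed under differentiation. So an integral solution $\eta$ defines an
$\cI$-valued point of Okamoto's space of initial conditions.

Okamoto's B\"acklund transformations \cite{Oka} include the translations of
$\theta$ by $2\IZ^4$. They are given by rational formulae and extend to
isomorphisms between the spaces of initial conditions \cite{NTY}, so they act
on all solutions and preserve both integrality and algebraicity. We may
therefore assume that \eqref{eqn: generic} holds and that all the $\theta_i$
have real part greater than one. The second condition excludes the degenerate
solutions $\eta\equiv0,1,t,\infty$.

The formulae of Jimbo--Miwa \cite{JM} now give an isomonodromic family of
Fuchsian systems whose entries are rational in $t,\eta,\eta'$. Here $A_4$ is
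diagonal and $\eta$ is the zero of the upper right entry of the connection
matrix. Choose a pole with irrational exponent, and use a M\"obius
transformation over $\IC(t)$ to put the other three at fixed finite points. The
position of the chosen pole is then a M\"obius function of $t$, which we take
as the new time; we may assume it is finite at $t_0$. In this way we get a
solution in $\M(\cI)$. By the Painlev\'e property it is holomorphic at the base
point, and by Theorem \ref{thm: schles} it is algebraic. Thus the Fuchsian
system is conjugate to one with algebraic entries, and $\eta$ is algebraic.
\end{proof}

\begin{rmk}\label{rmk: rational}
Suppose instead that $n=4$ and that all the exponents are rational. Then the
linear system underlying an integral solution has nilpotent $p$-curvature for
almost all $p$. To see this use the notation of Section 3, where now all
$m_i=0$. The polynomial $\Pi^2\det\psi_x$ has degree at most four and vanishes
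at the four points $X_i$, so $\det\psi_x=c/\Pi$. Suppose $c\ne0$. Then
$M=f\,\Pi\psi_x$ for some $f\in F^p(X)$, and $\det M=cf^2\Pi$ is a polynomial
of degree at most two. Since $\Pi$ has four simple zeros this forces $f=0$.
But then $\psi_t=0$, so $\psi_x$ is regular at $x=t$, which is impossible as
its determinant has a pole there.
\end{rmk}

\section{Examples}

Consider first the family $\theta=(0,0,0,2\mu)$ studied by
Dubrovin--Mazzocco. For $2\mu\notin\IZ$ they showed that its algebraic
solutions come from the finite real reflection groups of rank three \cite{DM},
so these occur only for rational $\mu$. Hence for irrational $\mu$ there is no
integral solution at all. For instance $(2\mu-1)^2=2$ gives a Painlev\'e
equation with rational coefficients. Choose any rational numbers $t_0\ne0,1$,
$\eta(t_0)\ne0,1,t_0$ and $\eta'(t_0)$. The resulting series in $\IQ[[t-t_0]]$
always has infinitely many primes in its denominators.

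More generally PVI governs the rank three systems of \cite{Boa}, whose
monodromy is generated by three pseudo-reflections. If $\lambda_i$ are the
traces of their rank one residues and $-\mu_i$ are the eigenvalues at infinity,
then $\theta_i=\lambda_i-\mu_1$ for $i\le3$ and $\theta_4=\mu_2-\mu_3$. Since
$\sum\lambda_i=\sum\mu_i$, the main theorem applies whenever two of these six
numbers have an irrational difference.

The criterion also gives information about Riccati equations, with any number
of singular points.

\begin{cor}
Let $\phi$ be a nonzero solution of a second order linear equation over
$\IC(t)$ which has a regular singular point where the difference of the
exponents is irrational. If $\phi'/\phi$ is integral at some non-singular
point, then it is algebraic.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm: criterion} to the Riccati equation on
$\Mbar=\IP^1\times\IP^1$, using the primes at which the difference of the
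exponents is not in $\IF_p$. The discriminant $\Delta$ of the $p$-curvature of
the linear equation is a rational function of $t^p$ of bounded degree, and it
is nonzero by \eqref{eqn: jacobson}. The reduction of $\phi'/\phi$ is a
horizontal line, and so is an eigenline of the $p$-curvature. Thus
$L\subset k(t,\sqrt\Delta)$, which gives (a). Property (b) is automatic, and
$\Psi=\pm\sqrt\Delta$ gives (c).
\end{proof}

For example, the exponents of Legendre's equation
$(1-t^2)\phi''-2t\phi'+\phi=0$ at infinity differ by $\sqrt5$. Its monodromy is
irreducible and contains a nontrivial unipotent element, so $\phi'/\phi$ is
never algebraic. Thus the solution $u\in\IQ[[t]]$ of
$(1-t^2)(u'+u^2)-2tu+1=0$ has infinitely many primes in its denominators, for
every choice of $u(0)\in\IQ$.

\section{Conclusion/Outlook}

We have seen that an irrational exponent makes the rank two isomonodromy
equations rigid at a positive proportion of primes. Modulo such a prime there
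are only boundedly many solutions, and each has a unique, overconvergent, lift.
The gains from all these primes outweigh any loss at the remaining places, and
so integral solutions are algebraic.

We leave the following questions open.

\noindent
1) Does the theorem hold for rational exponents? This is the case containing
the solutions attached to finite complex reflection groups, and our method
gives no gain there. By Remark \ref{rmk: rational} only globally nilpotent
initial conditions need be considered. The Bombieri--Dwork conjecture predicts
that these are of geometric origin, which is close to the situation treated in
\cite{LL1}.

\noindent
2) The conjecture of \cite{LL1} has a stronger form, in which only the first
$\omega(p)$ coefficients are assumed to be $p$-integral, with
$\omega(p)/p\to\infty$. Is this true for irrational exponents? Our argument
uses all the coefficients, both to identify the solution with its canonical
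lift and to avoid losses at the other primes.

\noindent
3) What happens in higher rank? Theorem \ref{thm: criterion} makes no
assumption on the rank, so the problem is to extend Proposition
\ref{prop: modp}. A natural first case is that of a moving pole whose monodromy
is a pseudo-reflection of infinite order.

\end{document}
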